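\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\er}{{\Diamond}}
\newcommand{\less}{{\smallsetminus}}
\newcommand{\MS}{{\medskip}}
\newcommand{\NI}{{\noindent}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\wh}{\widehat}
\newcommand{\id}{{\rm id}}
\newcommand{\se}{\stackrel{s}{\hookrightarrow}}

\begin{document}

\title{The stabilized symplectic embedding problem for balls of higher dimension}
\author{Claude}
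\date{Autonomous unpublished manuscript}
\keywords{stabilized symplectic embeddings, ellipsoids, Lagrangian tori, disc potentials}
\subjclass[2020]{53D05, 53D12}

\begin{abstract}
For all $n\ge 3$ and $k\ge 2$ we determine when a four-dimensional ellipsoid, multiplied by arbitrarily large balls, embeds symplectically into $B^{2n}(\mu)\times\R^{2k}$. For $E(1,x)$ the threshold is $\mu=(n+1)x/(x+1)$ for every $x\ge1$, so the Fibonacci staircase of the case $n=2$ disappears. We also find the threshold for polydiscs and for concave toric domains. In particular the optimal constant for Guth's embeddings into these targets is $n+1$.
\end{abstract}

\maketitle

\section{Preliminaries}

Symplectic embeddings between ellipsoids are well understood in dimension four and poorly understood above it. The best studied higher-dimensional case is the stabilized problem, whose target is a four-ball times a Euclidean space. This paper treats the same problem when the target is a ball of any larger dimension times a Euclidean space.

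On $\C^n$ write $z_j=\sqrt{y_j/\pi}\,e^{2\pi i\theta_j}$, so that the standard Liouville form is $\la=\sum y_j\,d\theta_j$. We use the domains
\begin{gather*}
E(a_1,\dots,a_n)=\{\textstyle\sum y_j/a_j\le1\},\qquad P(a_1,\dots,a_n)=\{y_j\le a_j\ \forall j\},\\
Z(s)=\{z\in\C^2 \mid \min(y_1,y_2)\le s\},
\end{gather*}
the ball $B^{2n}(\mu)=E(\mu,\dots,\mu)$ and the disc $D(a)=B^2(a)$. The symbol $\se$ denotes a symplectic embedding. For compact $X\subset\C^2$ and $n\ge2$, $k\ge1$ put
$$
c_{n,k}(X):=\inf\bigl\{\mu \mid X\times B^{2(n+k-2)}(S)\se B^{2n}(\mu)\times\R^{2k}\ \mbox{ for all } S>0\bigr\}.
$$
The following is known, where $\tau$ is the golden mean.

\begin{itemize}
\item $c_{n,k}(X)$ is finite. This is a consequence of Guth's theorem \cite{Gu}.
\item For $x\le\tau^4$ the function $c_{2,k}(E(1,x))$ is the Fibonacci staircase of \cite{MS}, by Cristofaro-Gardiner--Hind \cite{CGH}.
\item For $x\ge\tau^4$ we have $c_{2,k}(E(1,x))=\frac{3x}{x+1}$. The limiting value $3$ was found by Hind--Kerman \cite{HK} and the upper bound by Hind \cite{Hi}. Equality was proved at special points in \cite{CGHM}, at $x=3m-1$ by McDuff \cite{M}, and in general by McDuff--Siegel \cite{MSi}.
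\item For higher-dimensional ellipsoids, Faisal \cite{Fa} gives lower bounds in terms of the Lagrangian capacity.
\end{itemize}

When $n\ge3$ the domain has $n-2$ more long directions than the target has unbounded ones, and these must be folded into the ball. I know of no earlier construction that does so optimally. Here is our result.

\begin{theorem}\label{thm:1}
Let $n\ge3$ and $k\ge2$, and let $X\subset\C^2$ be compact with $P(s,s)\subset X\subset Z(s)$. Then $c_{n,k}(X)=(n+1)s$. In particular
$$
c_{n,k}\bigl(E(1,x)\bigr)=\frac{(n+1)x}{x+1}\qquad\mbox{for all } x\ge1.
$$
\end{theorem}

The hypothesis holds for ellipsoids, polydiscs and concave toric domains, with $(s,s)$ the point at which the diagonal leaves the moment image. Taking $X=P(1,x)$ we see that $D(1)\times B^{2(n+k-1)}(S)$ embeds into $B^{2n}(\mu)\times\R^{2k}$ for all $S$ if $\mu>n+1$, and fails to do so for large $S$ if $\mu<n+1$. This extends the theorem of Hind--Kerman to balls of every dimension.

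The theorem combines two statements.

\begin{prop}\label{prop:up}{\bf (Construction)}
If $n\ge3$ and $\mu>(n+1)s$, then
$$
\bigl(Z(s)\cap P(S,S)\bigr)\times D(S)^n\se B^{2n}(\mu)\times\C^2\qquad\mbox{for all } S.
$$
\end{prop}

\begin{prop}\label{prop:low}{\bf (Obstruction)}
Let $n\ge3$ and $k\ge0$. If the polydisc $P(s,s,2s,\dots,2s)\subset\C^{n+k}$ embeds symplectically into $B^{2n}(\mu)\times\C^k$, then $\mu\ge(n+1)s$.
\end{prop}

The construction is the main new ingredient. We slice the domain by a pencil of irrational hyperplanes in its action coordinates. By Diophantine approximation, each slice is short in all but one of the directions of a suitable lattice basis, and so fits into the target by a toric map. Changes of basis are realized by isotopies that need only slightly more room. One factor $\C$ of the target holds the remaining long direction, and the other separates the slices. For this reason the case $k=1$ is not settled here; see Remark~\ref{rmk:end}.

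The obstruction rests on Tonkonog's theorem \cite{To} about monotone Lagrangian tori. The use of his work to obstruct stabilized embeddings appears in \cite{Fa}, and I claim no priority for the lower bound where it overlaps with that paper. The proof given below does not depend on \cite{Fa}.

\MS
\NI{\bf The stabilization lemma}

Let $(Q,d\la)$ be an exact symplectic manifold and $Y$ an open subset of a Euclidean space of the same dimension. An embedding into $Y$ is {\it exact} if it preserves $\la$ up to an exact form. Two exact embeddings are {\it isotopic near} a compact set $C\subset Q$ if their restrictions to some neighbourhood of $C$ are joined by a path of exact embeddings into $Y$. Such a path is generated by a Hamiltonian, which can be cut off. So the two embeddings then differ near $C$ by a symplectomorphism of $Y$.

Let $K\subset Q$ be compact and let $f$ be a smooth function defined near $K$. Write $K_I=K\cap f^{-1}(I)$ and $K_t=K_{\{t\}}$.

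\begin{defn}
A {\bf chain} in $Y$ over $[t',t'']$ is a subdivision $t'=t_0<\dots<t_l=t''$, together with exact embeddings $\Phi_j$ of neighbourhoods of $K_{[t_{j-1},t_j]}$ into $Y$, such that $\Phi_j$ and $\Phi_{j+1}$ are isotopic near $K_{t_j}$.
\end{defn}

The shear in the next proof is a form of the device, due to Polterovich, on which the embeddings of \cite{Gu} are based.

\begin{lemma}\label{le:stab}
Suppose that $K$ is invariant under the Hamiltonian flow of $f$, and that there is a chain in $Y$ over an interval containing $f(K)$. Then $K\times D(S)\se Y\times\C$ for all $S$.
\end{lemma}

\begin{proof}
Compose $\Phi_2,\Phi_3,\dots$ in turn with symplectomorphisms of $Y$, so that consecutive maps agree near $K_{t_j}$. They then define a symplectic immersion $\iota$ of a neighbourhood of $K$ that is injective on each $K_t$. Since $K$ is compact and $\iota$ is locally injective, there is $\eta>0$ such that distinct points $p,q\in K$ with $\iota(p)=\iota(q)$ satisfy $|f(p)-f(q)|\ge\eta$.

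Let $\Psi$ be the time one map of the Hamiltonian $(p,\zeta)\mapsto Lf(p)\,{\rm Im}\,\zeta$. It preserves $K\times\C$ and has the form $(p,\zeta)\mapsto(p',\zeta\pm Lf(p))$, where $f(p')=f(p)$. If $L\eta$ exceeds the diameter of $D(S)$, the symplectic immersion $(\iota\times\id)\circ\Psi$ is injective on $K\times D(S)$.
\end{proof}

\section{Constructing embeddings}

We first find chains for domains with one thin direction. Fix $m\ge2$ and let
$$
Q_m=\C\times T^m\times\R^m,\qquad \la=y\,d\theta+\textstyle\sum u_i\,d\phi_i,\qquad Y_m(\mu)={\rm int}\,B^{2m}(\mu)\times\C .
$$
The coordinates on $Y_m(\mu)$ are numbered $z_0,\dots,z_m$. Let $\La\cong\Z^m$ be the lattice of integral linear functions of $u$. For compact $C\subset\R^m$ put
$$
\wh C=D(s)\times T^m\times C,\qquad |a|=\max_C|a|\quad(a\in\La\otimes\R).
$$
An ordered basis $\ba=(a_1,\dots,a_m)$ of $\La$ is {\it positive} on $C$ if every $a_i$ is positive there. It is {\it $r$-small} if $|a_i|\le r$ for $i<m$. No bound is imposed on $a_m$.

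\MS
\NI{\bf Toric maps}

A basis $\ba$ determines angles $\al_1,\dots,\al_m$ on $T^m$, linear in $\phi$, with $\sum u_i\,d\phi_i=\sum a_i\,d\al_i$. Define $\Phi_\ba(z,\phi,u)=(z_0,\dots,z_m)$ by
$$
z_0=e^{-2\pi i(\al_1+\dots+\al_m)}z,\qquad z_j=\sqrt{(y+a_j)/\pi}\;e^{2\pi i\al_j}\quad(1\le j\le m).
$$
This is an embedding that preserves $\la$ on the set where all $y+a_j$ are positive. Its {\it action coordinates} are $(y,y+a_1,\dots,y+a_m)$. We shall use the fact that a map which preserves $\la$, and is linear in the actions and in the angles, is determined by its action coordinates.

The next two lemmas adapt Chekanov's isotopies of product tori and his special tori \cite{Ch} to our setting. The size of such isotopies was studied by Chekanov--Schlenk \cite{CS}.

\begin{lemma}\label{le:moves}
Let $\ba,\ba'$ be positive and $r$-small on $C$, and let $\mu>(m+1)(s+r)$. Then $\Phi_\ba$ and $\Phi_{\ba'}$ are isotopic in $Y_m(\mu)$ near $\wh C$ in each of the following cases:
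\begin{itemize}
\item[(i)] $\ba'$ is obtained by replacing $a_m$ with $a_m\pm a_i$, for some $i<m$;
\item[(ii)] $|a_m|\le r$ and $\ba'$ is a permutation of $\ba$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By symmetry assume the sign is $+$. Let $\zeta\in\C^m$ be given by the formulas for $z_0,\dots,z_{m-1}$, with $\al_m$ omitted from the first. Then $(\zeta,\al_m,a_m)$ is an embedding into $\C^m\times S^1\times(0,\infty)$ that preserves $\la$. For a unit vector $e\in\C^m$, let $U_e(\al)$ be the unitary map that multiplies $e$ by $e^{-2\pi i\al}$ and fixes $e^\perp$. Put
$$
\Theta_e(\zeta,\al,p)=\Bigl(U_e(\al)\zeta,\ \sqrt{p/\pi+|\langle\zeta,e\rangle|^2}\;e^{2\pi i\al}\Bigr),\qquad p>0 .
$$
This embedding preserves $\la$: that is clear when $e$ is a coordinate vector, and follows in general by unitary invariance. The map $\Theta_e(\zeta,\al_m,a_m)$ equals $\Phi_\ba$ for $e=e_0$ and $\Phi_{\ba'}$ for $e=e_i$. Move $e$ from $e_0$ to $e_i$. The first $m$ coordinates stay in $B^{2m}(m(s+r))$ throughout.

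(ii) The two maps differ by an element of the connected group $U(m+1)$, and they send $\wh C$ into $B^{2m+2}\bigl((m+1)(s+r)\bigr)\subset Y_m(\mu)$.
\end{proof}

We call (i) and (ii) {\it moves at scale $r$}. If all elements involved are positive and have norm at most $r$, any replacement of $a_j$ by $a_j\pm a_i$ is a composite of such moves.

We also need a map that allows the small elements to change sign. Choose an area preserving embedding $\ka$ of a neighbourhood of $D(s)$ into the annulus $\{r<y<s+2r\}$. If $\ba$ is $r$-small and $a_m>0$ on $C$, then $\Phi^\ka_\ba:=\Phi_\ba\circ(\ka\times\id)$ is an exact embedding near $\wh C$.

\begin{lemma}\label{le:slit}
In this situation let $\mu>m(s+4r)$. Then $\Phi^\ka_\ba(\wh C)\subset Y_m(\mu)$, and the following hold in $Y_m(\mu)$ near $\wh C$.
\begin{itemize}
\item[(i)] If $\ba$ is positive on $C$, then $\Phi^\ka_\ba$ is isotopic to $\Phi_\ba$.
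\item[(ii)] Suppose that for some $j<m$ we have $a_j<0$ and $a_j<a_i$ on $C$ for all $i\ne j$. Then $\Phi^\ka_\ba$ is isotopic to $\Phi_{\ba'}$, where $\ba'$ is the positive $2r$-small basis $a_j'=-a_j$, $a'_i=a_i-a_j$.
\end{itemize}
\end{lemma}

\begin{proof}
The first claim is immediate. For (i), deform $\ka$ to the inclusion through area preserving embeddings into ${\rm int}\,D(s+2r)$.

For (ii), write $a_j=\langle\xi,u\rangle$ with $\xi\in\Z^m$. On the disc $\ka(D(s))$ the angle $\theta$ has a real lift $\tilde\theta$. The maps
$$
\Xi_\sigma(y,\theta,\phi,u)=\bigl(y+\sigma a_j,\ \theta,\ \phi-\sigma\tilde\theta\xi,\ u\bigr),\qquad 0\le\sigma\le1,
$$
are embeddings near $\ka(D(s))\times T^m\times C$. They preserve $\la$ and keep the first coordinate in $(0,s+2r)$. The action coordinates of $\Phi_{\ba'}\circ\Xi_1$ are those of $\Phi_\ba$ with the entries $0$ and $j$ exchanged. So these two maps differ by an element of $U(m)$, which preserves $Y_m(\mu)$. Hence $\Phi^\ka_\ba$ is isotopic to $\Phi_{\ba'}\circ\Xi_1\circ(\ka\times\id)$, then to $\Phi_{\ba'}\circ(\ka\times\id)$, and finally to $\Phi_{\ba'}$ as in (i).
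\end{proof}

\NI{\bf Small bases}

In the next two lemmas $|\cdot|$ is any seminorm on $\La\otimes\R$, and $m\ge1$. The first is a standard fact from the geometry of numbers.

\begin{lemma}\label{le:basis}
Let $c_1,\dots,c_m\in\La$ be linearly independent, with $|c_i|\le r$. Then $\La$ has a basis with $a_j\in{\rm span}_\R(c_1,\dots,c_j)$ and $|a_j|\le mr$ for all $j$. If $c_1,\dots,c_l$ are part of a basis, we may take $a_j=c_j$ for $j\le l$.
\end{lemma}

\begin{proof}
Take any basis adapted to the flag, beginning with $c_1,\dots,c_l$, and write $a_j=\sum_{i\le j}\sigma_ic_i$. Then $1/\sigma_j$ is an integer. Subtracting integer multiples of the earlier $c_i$ makes all $|\sigma_i|\le1$.
\end{proof}

An {\it elementary operation} on a basis is a permutation, a change of sign of one element, or a replacement of $a_j$ by $a_j\pm a_i$.

\begin{lemma}\label{le:unsigned}
There is a constant $A_m$ with the following property. Any two bases whose elements all have norm $\le r$ are joined by elementary operations, through bases whose elements all have norm $\le A_mr$. If they have the same first element, it may be kept fixed.
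\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=1$ being trivial. Suppose first that both bases begin with $a_1$. Apply the lemma to $\La/\Z a_1$ with the quotient seminorm. A class of norm $\le r'$ has a lift of norm $\le r'+r$. By convexity, two lifts of a class are joined by steps $\pm a_1$ without exceeding the larger of their norms. So the sequence of operations lifts, with a bound of the required form.

In general let $c$ be the first element of the second basis. By Lemma~\ref{le:basis} and the case just treated, we may enlarge $r$ by a fixed factor and assume that $c=pa_1+qa_2$. After changing signs, $p,q\ge0$. If $p,q\ge1$ then
$$
a_1+a_2=\frac{c+(q-1)a_1+(p-1)a_2}{p+q-1}
$$
has norm $\le r$. Replacing the appropriate one of $a_1,a_2$ by this sum performs a step of the Euclidean algorithm on $(p,q)$. So we reach a basis containing $c$, and the first case applies.
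\end{proof}

We return to $m\ge2$ and $|a|=\max_C|a|$. Fix an integer $M\ge1$. From now on $A$ denotes a constant that depends only on $m$ and $M$, and may grow from line to line.

\begin{lemma}\label{le:pos}
Let $H\subset\R^m$ be a linear hyperplane that contains no nonzero integer point. Let $C\subset H$ be compact, and suppose that $1\le w\le M$ on $C$ for some linear function $w$. Then for every $r>0$:
\begin{itemize}
\item[(i)] there is a positive $r$-small basis;
\item[(ii)] any two positive $r$-small bases are joined by moves at scale $Ar$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $C\neq\emptyset$. Call $b\in\La$ a {\it pivot} if $0<|b|\le2M\min_Cb$. We make two observations.

(a) Let $c_1,\dots,c_{m-1}\in\La$ be independent, with norms $\le r$. Their common kernel is a rational line, which is not in $H$. So they restrict to a basis of $H^*$, and every coset of their integer span contains an element $b$ with $|b-3mrw|\le mr$. Any such $b$ satisfies $2mr\le b\le(3M+1)mr$ on $C$, and so is a pivot of norm $\le Ar$.

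(b) Let $b$ be a pivot with $|b|\le r$, and put $L=\lceil3Mr/|b|\rceil$. Then $|Lb|\le Ar$, and $a+Lb$ is positive whenever $|a|\le r$.

By Kronecker's theorem $\La$ restricts to a dense subgroup of $H^*$. Hence $\La$ is generated by elements of arbitrarily small norm, and by Lemma~\ref{le:basis} has a basis of such elements. Use (a) to replace $a_m$ by a pivot, and (b) to make the other elements positive. This proves (i). We prove (ii) in three steps.

\MS
\NI{\it Step 1: we may assume that $a_m$ is a pivot of norm $\le r$.}
Add $a_1$ to $a_m$ until $a_m>mr$ on $C$. Then write $3mrw-a_m=\sum_{i<m}\tau_ia_i$ on $H$, and follow the elements
$$
a_m+\textstyle\sum_{i<m}\lfloor\sigma\tau_i\rfloor a_i,\qquad0\le\sigma\le1,
$$
changing one coefficient by $\pm1$ at a time. Each is within $(m-1)r$ of a function $(1-\sigma)a_m+3\sigma mrw>mr$, and so is positive. The last is a pivot as in (a). Do this for both bases, and rename $Ar$ as $r$.

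\MS
If $m=2$, every nonzero element of $\La$ is either positive or negative on $C$. Join the bases as in Lemma~\ref{le:unsigned}, and replace each element by the positive one of $\pm a$. Up to order, two consecutive bases are then equal, or are two of the pairs in a triple $c,c',c+c'$ of positive elements. In the latter case they are joined by moves through $(c,c')$. So from now on let $m\ge3$.

\MS
\NI{\it Step 2: the bases have a common pivot $b$.}
Join them by Lemma~\ref{le:unsigned}, keeping $b$ fixed. Since there are at least two other elements, each change of sign can be replaced by the operations
$$
(p,q)\to(p,p+q)\to(-q,p+q)\to(-q,p)\to(p,-q).
$$
All norms in the sequence are still $\le Ar$. Choose $L$ by (b) for this bound, and add $Lb$ to every element other than $b$ of every basis in the sequence. All these bases become positive, and the two end ones are joined to the given bases by adding $b$ repeatedly. Permutations and additions of $\pm b$ remain of the same form. An operation $a_j\to a_j+a_i$ with $a_i\ne b$ is achieved by adding $a_i+Lb$ and then subtracting $b$ a total of $L$ times, and this passes only through positive bases. An operation $a_j\to a_j-a_i$ is the inverse of one of these.

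\MS
\NI{\it Step 3: the bases have different pivots $b,b'$.}
These are primitive and positive, hence independent. By Lemma~\ref{le:basis} there is a basis $(c_i)$, with norms $\le Ar$, such that $b,b'$ lie in the span of $c_1,c_2$. By (a), the coset of $c_m$ modulo $c_1,\dots,c_{m-1}$ contains a pivot $b''$ of norm $\le Ar$. As $m\ge3$, each of the pairs $(b,b'')$ and $(b',b'')$ is part of a basis. By Lemma~\ref{le:basis} and (b), each is part of a positive basis with norms $\le Ar$. Now apply Step~2 three times.
\end{proof}

\NI{\bf One thin direction}

Let $\Pi\subset\R^m$ be compact, and let $w\in\La$ satisfy $1\le w\le M$ on $\Pi$. Let $\nu$ be a real linear function such that
\begin{equation}\label{eq:gen}
\nu(v)\neq0\ \mbox{ for every nonzero integer point $v$ with } w(v)=0 .
\end{equation}
Put $f=\nu/w$, $H_t=\{\nu=tw\}$ and $\Pi_I=\Pi\cap f^{-1}(I)$. Call $t$ {\it generic} if $H_t$ contains no nonzero integer point. By \eqref{eq:gen}, all but countably many $t$ are generic. For every other $t$, the integer points of $H_t$ are the multiples of one vector $v$ with $w(v)>0$.

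\begin{lemma}\label{le:special}
Let $t$ be nongeneric and $r>0$. For every sufficiently small $\delta>0$ there is a basis $\ba$ such that
\begin{itemize}
\item $\ba$ is $Ar$-small, and $a_m>0$, on $C=\Pi_{[t-\delta,t+\delta]}$;
\item $\ba$ is positive on $\Pi_{t+\delta}$;
\item $\ba$ satisfies the hypothesis of Lemma~\ref{le:slit}\,(ii) on $\Pi_{t-\delta}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\La_v=\{a\in\La\mid a(v)=0\}$. By Kronecker's theorem its image in $(H_t/\R v)^*$ is dense. Hence $\La_v$ contains $m-1$ independent elements of norm $<r$ on $\Pi_t$. There is also $a_m\in\La$ with $a_m(v)=1$ that is so close to $w/w(v)$ on $\Pi_t$ as to be positive. For small $\delta$ these properties hold on $C$, where we now take norms.

The function $\nu-tw$ vanishes at $v$, so lies in $\La_v\otimes\R$, and it equals $(t'-t)w$ on $\Pi_{t'}$. Choose a nonzero $b_0\in\La_v$ within $mr$ of $3mr(\nu-tw)/\delta$. Then $|b_0|\le Ar$, while
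$$
b_0\ge2mr\ \mbox{ on }\Pi_{t+\delta},\qquad b_0\le-2mr\ \mbox{ on }\Pi_{t-\delta}.
$$
Let $a_1$ be the primitive element of which $b_0$ is a positive multiple. Extend it to a basis $a_1,c_2,\dots,c_{m-1}$ of $\La_v$ with norms $\le Ar$, and put $a_i=c_i+iLb_0$ for $2\le i<m$. If the integer $L$ is large enough, depending only on $m$ and $M$, then all $a_i$ are positive on $\Pi_{t+\delta}$, and $a_{m-1}$ is negative and strictly the smallest on $\Pi_{t-\delta}$.
\end{proof}

\begin{prop}\label{prop:one}
Let $\mu>(m+1)s$. There is $r_0>0$, depending only on $m,M,s$ and $\mu$, with the following property. Let $t'<t''$ be generic, and let $\ba',\ba''$ be positive bases on $\Pi_{t'},\Pi_{t''}$ that are $r$-small for some $r<r_0$. Then $K=\wh\Pi$ has a chain in $Y_m(\mu)$ over $[t',t'']$ that begins with $\Phi_{\ba'}$ and ends with $\Phi_{\ba''}$.
\end{prop}

\begin{proof}
Choose $r_0$ so that $(m+1)(s+4Ar_0)<\mu$, where $A\ge1$ is as in Lemma~\ref{le:pos}. Call $t$ {\it good} if some basis is positive on $\Pi_t$ and $r$-small there with $r<r_0$. By compactness the same basis then works on $\Pi_I$ for an open interval $I\ni t$. Generic $t$ are good by Lemma~\ref{le:pos}\,(i). By Lemmas~\ref{le:special} and~\ref{le:slit}, every nongeneric $t$ has a punctured neighbourhood of good points. So only finitely many points of $[t',t'']$ are not good.

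Surround these by disjoint intervals $[t-\delta,t+\delta]\subset(t',t'')$ with generic endpoints. On each use the map $\Phi^\ka_\ba$, with $\ba$ from Lemma~\ref{le:special} for a sufficiently small $r$. Subdivide the rest of $[t',t'']$ at generic points, so finely that on each piece one basis $\ba$ is positive and $r_0$-small, and use $\Phi_\ba$ there. We may take $\ba'$ on the first piece and $\ba''$ on the last. At each subdivision point the two maps are isotopic, by Lemmas~\ref{le:slit}, \ref{le:pos}\,(ii) and~\ref{le:moves}.
\end{proof}

\NI{\bf The construction}

The set $Z(s)$ has two arms, each with one thin direction. We choose a pencil that is almost parallel to the wall $y_1=y_2$ between them. The slices that meet the wall then have $y_2$ close to $y_1$, and on them we may carry $z_2$ along unchanged.

\begin{proof}[Proof of Proposition~\ref{prop:up}]
Let $m=n-1\ge2$, $Q=\C^2\times T^m\times\R^m$ and $\ga=y_2-y_1$. Fix an integer $M>S+1$. Choose $\vartheta\in(0,1)$ and $\vartheta_3,\dots,\vartheta_m$ so that these numbers together with $1$ are rationally independent. For a large integer $q$, chosen below, put
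$$
\nu_0=u_2+\vartheta_3u_3+\dots+\vartheta_mu_m,\qquad f=\frac{\nu_0+(q+\vartheta)\ga}{u_1},
$$
$$
K=\bigl\{(z,\phi,u)\in Q \mid z\in Z(s),\ u\in[1,M]^m,\ |f|\le T\bigr\}.
$$
This set is compact and invariant under the flow of $f$. The disc $D(S)$ embeds into $S^1\times[1,M]$. So, when $T$ is large, $K$ contains a copy of $(Z(s)\cap P(S,S))\times D(S)^{n-1}$. By Lemma~\ref{le:stab} it suffices to find a chain for $K$ in $Y_n(\mu)$ over $[-T,T]$.

Fix $t_*>\max|\nu_0/u_1|$ on $[1,M]^m$. On $K_t$ we have $(q+\vartheta)\ga=tu_1-\nu_0$. Hence $\ga>0$ on $K_t$ if $t\ge t_*$, and $\ga<0$ if $t\le-t_*$. Moreover
$$
q|\ga|\le B:=(2t_*+1)M\qquad\mbox{if }|t|\le t_*+1 .
$$
Choose $t'\in(-t_*-1,-t_*)$ and $t''\in(t_*,t_*+1)$. We take them, and later $\pm T$, to be generic for the pencil $\nu_0/u_1$ on $\R^m$, and also for the pencil $f$ on the space $\R^n$ with coordinates $(\ga,u)$, for every $q$. Both pencils satisfy \eqref{eq:gen} with $w=u_1$.

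\MS
\NI{\it The middle part.} Choose $s'>s$ with $(n+1)s'<\mu$, and let $r>0$ be small. Apply Proposition~\ref{prop:one} with $s'$ in place of $s$, with $\mu-s'>(m+1)s'$ in place of $\mu$, and with
$$
\Pi'=[1,M]\times[-M-B,M+B]^{m-1},\qquad f'=\nu_0/u_1 .
$$
We get a chain $\Phi_1,\dots,\Phi_l$ in $Y_m(\mu-s')$ over $[t',t'']$. It begins with $\Phi_{\ba'}$ and ends with $\Phi_{\ba''}$, where $\ba',\ba''$ are positive and $r$-small. None of this depends on $q$.

Let $\sigma_q$ be the diffeomorphism of $Q$ given by
$$
\theta_1\mapsto\theta_1+q\phi_2,\qquad\theta_2\mapsto\theta_2-q\phi_2,\qquad u_2\mapsto u_2+q\ga ,
$$
with the other coordinates unchanged. It preserves $\la$. Regard $Q$ as the product of $Q_m$, with coordinates $(z_1,\phi,u)$, and the $z_2$-plane. On $K_{[t',t'']}$ we have $|\ga|\le B/q$. So for large $q$ the map $\sigma_q$ sends this set into
$$
\bigl(D(s')\times T^m\times\Pi'\bigr)\times D(s'),
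$$
and $f'\circ\sigma_q=f-\vartheta\ga/u_1$ differs there from $f$ by at most $B/q$. The embeddings and isotopies of a chain are defined on neighbourhoods of compact sets, and $Y_m(\mu-s')\times D(s')\subset Y_n(\mu)$ after reordering coordinates. Therefore, for large $q$, the maps $(\Phi_j\times\id)\circ\sigma_q$ form a chain for $K$ in $Y_n(\mu)$ over $[t',t'']$. We also take $q$ so large that $B/q\le r$, and that the bases $\ba',\ba''$, composed with $\sigma_q$, are positive and $2r$-small on $K_{t'},K_{t''}$.

\MS
\NI{\it The two arms.} Where $y_2>0$, the map
$$
(z_1,z_2,\phi,u)\mapsto\bigl(e^{2\pi i\theta_2}z_1,\ (\theta_2,\phi),\ (\ga,u)\bigr)\in Q_n
$$
preserves $\la$. It identifies $K_{[t'',T]}$ with $\wh\Pi$, where $\Pi=\{(\ga,u)\mid u\in[1,M]^m,\ t''\le f\le T\}$. The last map of the middle chain has action coordinates
$$
\bigl(y_1,\ y_1+\ga,\ y_1+a_1''\circ\sigma_q,\ \dots,\ y_1+a_m''\circ\sigma_q\bigr).
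$$
So near $K_{t''}$ it is the toric map of the positive $2r$-small basis $(\ga,\ a_i''\circ\sigma_q)$. Since $\mu>(n+1)s$ and $r$ is small, Proposition~\ref{prop:one} in rank $n$ extends the chain over $[t'',T]$. Here it matters that $r_0$ does not depend on $q$.

Over $[-T,t']$ we argue in the same way, with $z_1$ and $z_2$ exchanged. The action coordinates of the first map of the middle chain are now written relative to $y_2$, which gives the positive $3r$-small basis $(-\ga,\ a_i'\circ\sigma_q-\ga)$. The first two coordinates of the target are exchanged, and this is undone by a path in $U(n)$. The three chains join to give the required one.
\end{proof}

\section{Constructing obstructions}

A Lagrangian torus $L$ in a symplectic manifold $X$ is {\it monotone} if area and Maslov index are positively proportional on $H_2(X,L)$. Its {\it potential} is the Laurent polynomial $W_L=\sum n_vx^v$. Here $n_v$ is the signed count of $J$-holomorphic discs of Maslov index two, with boundary class $v\in H_1(L)$, whose boundary passes through a given point. The count is independent of the generic tame $J$. This holds for closed $X$, and also for $\C P^n\times\C^k$ if $J$ is standard outside a compact set. The {\it periods} of a Laurent polynomial are the constant terms of its powers. We use the following result.

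\begin{theorem}[{Tonkonog \cite[Theorem~1.1, Corollary~1.2]{To}}]\label{thm:T}
In a closed monotone symplectic manifold, the potentials of all monotone Lagrangian tori have the same periods.
\end{theorem}

\NI{\bf Closing up the target}

Theorem~\ref{thm:T} needs a closed manifold, while we have no control on the extent of our embedding in $\C^k$. We get around this with the monotone twistor spaces of Reznikov \cite{Re} and Fine--Panov \cite{FP}.

\begin{lemma}\label{le:tw}
For all $r,T>0$ there is a closed symplectic $12$-manifold $V$, with $[\om]=r\,c_1(V)$, that contains $S^2\times B^{10}(T)$, where $S^2$ has area $2r$.
\end{lemma}

\begin{proof}
Let $G=SO_0(6,1)$, and let $\mathcal Z=G/U(3)$ be the twistor space of hyperbolic $6$-space. It is a coadjoint orbit of $G$. By \cite{Re,FP} its symplectic form can be scaled so that $[\om]=r\,c_1$ on $\Gamma\backslash\mathcal Z$, for every torsion free cocompact lattice $\Gamma\subset G$.

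In the upper half space model, the group $\R^5$ of horizontal translations acts freely on $\mathcal Z$. So its moment map $\rho:\mathcal Z\to\R^5$ is a submersion. This map is equivariant under the similarity group $\R^5\rtimes(\R_+\times SO(5))$, which is transitive on $\mathcal Z$ because $SO(5)$ is transitive on $SO(6)/U(3)$. Hence the image of $\rho$ is $\R^5\less\{0\}$, and a level set $\Sigma$ is an orbit of $\R^5\rtimes SO(4)$. The reduced space $\Sigma/\R^5$ is thus a symplectic surface on which $SO(4)$ acts transitively, so is a sphere.

It follows that $\Sigma\cong S^2\times\R^5$ is coisotropic, with form pulled back from $S^2$. Apply the coisotropic neighbourhood theorem to the compact submanifold $\Sigma/\Z^5$ of $\mathcal Z/\Z^5$, and lift the result. This shows that $\mathcal Z$ contains $S^2\times\{|p|<\epsilon\}\subset S^2\times T^*\R^5$ for some $\epsilon>0$. The linear maps $(q,p)\mapsto(cq,p/c)$ place $B^{10}(T)$ in $\{|p|<\epsilon\}$.

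A closed hyperbolic $6$-manifold has finite covers of arbitrarily large injectivity radius. So the compact set $S^2\times B^{10}(T)$ embeds in some $V=\Gamma\backslash\mathcal Z$. The sphere has Chern number $2$, and therefore area $2r$.
\end{proof}

Let $\C P^n(\mu)$ be projective space with lines of area $\mu$, and put $W_n=x_1+\dots+x_n+(x_1\cdots x_n)^{-1}$.

\begin{lemma}\label{le:per}
Let $k=5j$, and let $L\subset\C P^n(\mu)\times\C^k$ be a monotone Lagrangian torus. Then $W_L$ has the same periods as $W_n$.
\end{lemma}

\begin{proof}
Let $r=\mu/(n+1)$, which is the area of a disc of Maslov index two. Let $L_0$ be the product of the Clifford torus with $k$ circles of area $r$. By \cite{CO} its potential is $W_n+x_{n+1}+\dots+x_{n+k}$, which has the same periods as $W_n$. Let $F\subset(S^2)^j$ be the product of the equators.

For large $T$, the tori $L\times F$ and $L_0\times F$ lie in the simply connected subset
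$$
U=\C P^n(\mu)\times B^{2k}(T)\times(S^2)^j
$$
of the closed monotone manifold $\C P^n(\mu)\times V^j$, and so are monotone in this manifold. On $U$ use the product of the standard complex structure on $(S^2)^j$ with a regular $J$ for $L$ or $L_0$. The latter is standard outside a compact set that does not depend on $T$. A holomorphic disc that leaves $U$ must cross a wide spherical shell in $\C^k$, where its projection is holomorphic. By the monotonicity inequality its area exceeds $r$ when $T$ is large.

Thus all discs of Maslov index two lie in $U$, and each is constant in one of the two factors. The potentials are therefore $W_L+W_F$ and $W_{L_0}+W_F$, and they have the same periods by Theorem~\ref{thm:T}. The exponential generating series of the periods is multiplicative for sums in disjoint variables, so the factor coming from $W_F$ cancels.
\end{proof}

\NI{\bf Two variables do not suffice}

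The next argument is of a standard kind; compare Harder--Kramer-Miller \cite{HKM}.

\begin{lemma}\label{le:mon}
If $n\ge3$, no Laurent polynomial in two variables has the same periods as $W_n$.
\end{lemma}

\begin{proof}
The ordinary generating series of the periods of $W_n$ is
$$
g(t)=\sum_{d\ge0}\frac{((n+1)d)!}{(d!)^{n+1}}\,t^{(n+1)d}
={}_nF_{n-1}\Bigl(\tfrac1{n+1},\dots,\tfrac n{n+1};1,\dots,1;z\Bigr),
$$
where $z=((n+1)t)^{n+1}$. The hypergeometric equation in $z$ has irreducible monodromy of rank $n$, and its local monodromy at $0$ is a single unipotent Jordan block \cite[\S3]{BH}. Its pullback $\mathcal V$ to the $t$-line is semisimple by Clifford's theorem, and still has a single Jordan block at $0$. Hence $\mathcal V$ is irreducible, and is spanned by the analytic continuations of $g$.

Suppose that $W(x_1,x_2)$ has the same periods. Let $\mathbb T=(\C^*)^2$ and $C_t=\{tW=1\}\subset\mathbb T$. For small $t$,
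$$
g(t)=\frac1{(2\pi i)^2}\int_{|x_1|=|x_2|=1}\frac1{1-tW}\,\frac{dx_1\,dx_2}{x_1x_2}.
$$
So, away from finitely many $t$, the system $\mathcal V$ is a subquotient of the local system $H_2(\mathbb T\less C_t;\C)$. There is an exact sequence
$$
H_1(C_t)\to H_2(\mathbb T\less C_t)\to H_2(\mathbb T).
$$
Let $\overline C_t$ be the smooth compactification of $C_t$. Then $H_1(C_t)$ is an extension of $H_1(\overline C_t)$ by a system with finite monodromy, generated by loops about the punctures. By the monodromy theorem for curves, the local monodromy on $H_1(\overline C_t)$ has Jordan blocks of size at most $2$. The same then holds for every irreducible subquotient of $H_2(\mathbb T\less C_t)$, so $n\le2$.
\end{proof}

The remaining step uses a link between the potential of a torus and its possible deformations that goes back to Shelukhin--Tonkonog--Vianna \cite{STV}. We prove the case that we need.

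\begin{proof}[Proof of Proposition~\ref{prop:low}]
Suppose that $\mu<(n+1)s$. Increasing $\mu$ slightly and adding factors $D(2s)\subset\C$, we may assume that the polydisc is a subset of $\C P^n(\mu)\times\C^k$ and that $5$ divides $k$. Let $r=\mu/(n+1)<s$, and let $L$ be the torus $y_1=\dots=y_{n+k}=r$ in the polydisc. It is monotone, since $H_2(\C P^n\times\C^k,L)$ is generated by the line and the coordinate discs. Use the coordinate circles as a basis of $H_1(L)$.

We claim that $W_L$ contains no negative power of $x_i$ when $i\ge3$. Since $2s-r>r$, there is a function $\chi(y)$ with compact support in the open moment box of the polydisc, such that $\chi=1$ on $L$ and $1+r\chi_i>0$. Here $\chi_j=\partial\chi/\partial y_j$. Put $\om'=\om+r\,d(\chi\,d\theta_i)$. Near the support of $\chi$ define $J$ by $J\partial_{y_i}=c\,\partial_{\theta_i}$ and $J\partial_{y_j}=\partial_{\theta_j}$ for $j\ne i$. For $\xi=\sum(p_j\partial_{y_j}+q_j\partial_{\theta_j})$ we have
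$$
\om'(\xi,J\xi)=(1+r\chi_i)\bigl(cp_i^2+q_i^2/c\bigr)+\sum_{j\ne i}\bigl(p_j^2+q_j^2+r\chi_j(c\,p_ip_j+q_iq_j)\bigr).
$$
This is positive definite for small $c>0$. Extending and perturbing $J$, we get a regular almost complex structure that is tamed by both $\om$ and $\om'$. A holomorphic disc of Maslov index two with boundary class $v$ has $\om'$-area $r+rv_i$, which must be positive. Thus $v_i\ge0$, as claimed.

It follows that $W_L$ has the same periods as $W_L(x_1,x_2,0,\dots,0)$. This contradicts Lemmas~\ref{le:per} and~\ref{le:mon}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Multiplying the embedding of Proposition~\ref{prop:up} by the identity of $\C^{k-2}$ gives $c_{n,k}(X)\le(n+1)s$. For large $S$ the product $X\times B^{2(n+k-2)}(S)$ contains the polydisc of Proposition~\ref{prop:low}, which gives the reverse inequality. For $X=E(1,x)$ we have $s=x/(x+1)$.
\end{proof}

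\begin{rmk}\label{rmk:end}\rm
(i) For $k=1$ we have proved only the lower bound $c_{n,1}(X)\ge(n+1)s$. Our embeddings also depend on $S$ in a discontinuous way. So we do not claim an embedding of the noncompact product $X\times\R^{2(n+k-2)}$, such as Pelayo--V\~u Ng\d{o}c \cite{PV} obtain for $n=2$.

\MS
\NI(ii) The hypothesis $n\ge3$ enters the obstruction only through Lemma~\ref{le:mon}. That lemma fails for $n=2$, since $W_2$ itself has two variables. The obstruction fails too: the Fibonacci staircase lies below $\frac{3x}{x+1}$ between its outer corners.

\MS
\NI(iii) The formula does not extend unchanged to three thin directions. The ball $B^6(3)$ contains $P(1,1,1)$ and lies in $\{\min y_j\le1\}$. But if $B^6(3)\times B^{2(k+1)}(S)$ embeds into $B^8(\mu)\times\R^{2k}$ for large $S$, the fourth Ekeland--Hofer capacity gives $\mu\ge6$, whereas $n+1=5$.
\hfill$\er$
\end{rmk}

\end{document}
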